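\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\la}{\lambda}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[The breakdown threshold at every irrational frequency]{The breakdown threshold of invariant graphs for strongly dissipative twist maps at every irrational frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study standard-like twist maps with small Jacobian $\la$ and perturbation $K\phi$, where $\phi'$ has a unique nondegenerate minimum. The dissipative standard map is an example. For every irrational $\omega$, we prove that an invariant graph of frequency $\omega$ exists, for a suitable drift, exactly when $K$ does not exceed a threshold $K_c(\omega)$. Below the threshold the graph is smooth and normally hyperbolic, and the minimal angle between its tangent and stable bundles is comparable to $K_c(\omega)-K$. At the threshold it is nowhere $C^1$, but it is still the global attractor and satisfies real a priori bounds. Its dynamics is conjugate to a rotation, and the conjugacy is quasisymmetric if and only if $\omega$ has bounded type. All the thresholds lie on one Lipschitz critical line. The smallness required of $\la$ does not depend on $\omega$.
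\end{abstract}

\maketitle

\section{\sc Introduction}

Fix $\la\in(0,1)$ and $\phi\in C^\infty(\T)$, where $\T=\R/\Z$. For a drift $a\in\R$ and an amplitude $K\ge0$, consider the twist map of $\T\times\R$ given by
\begin{equation}\label{F}
F_{a,K}(x,y):=\bigl(x+\la y+a+K\phi(x),\ \la y+a+K\phi(x)\bigr).
\end{equation}
Its Jacobian is $\la$. Up to a vertical translation, this is the family studied by Huang, Li and Wang \cite{HLW}. An \emph{invariant graph} is an invariant graph of a continuous function on $\T$. Its \emph{frequency} is the rotation number of the induced lift $g:\R\to\R$. We assume that
\begin{equation}\tag{H}\label{H}
\phi'(0)=-1,\qquad \phi'>-1\ \text{ on }\T\setminus\{0\},\qquad \phi'''(0)>0.
\end{equation}
After a translation and a rescaling, this condition holds on an open and dense set of functions. The choice $\phi(x)=-\frac1{2\pi}\sin2\pi x$ gives the dissipative standard map.

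It is shown in \cite{HLW} that $\|K\phi\|_{C^1}\le(1-\sqrt\la)^2$ guarantees a $C^1$ invariant graph, and that no larger bound works for all perturbations and drifts. That bound is governed by the worst case. It does not locate the disappearance of a given quasi-periodic graph, which leads to the following question.

\vspace{1ex}
\begin{itemize}[leftmargin=2em]
\item \textbf{Question:} {\it Given $\phi$ and an irrational $\omega$, for which $K$ is there an invariant graph of frequency $\omega$, and what are its geometry and dynamics at breakdown?}
\end{itemize}
\vspace{1ex}

In the limit $\la=0$, the map reduces to the circle map $x+a+K\phi(x)$, and the threshold is $K=1$. The theorems of Yoccoz \cite{Yo}, Herman \cite{He} and \'Swi\k atek \cite{Sw1,Sw2} describe the critical maps at that value. Numerical and renormalization studies \cite{FKS,ORSS,BBJ,Ra} predict that this picture survives for $\la>0$, with a critical line in the parameter plane. Calleja and Figueras \cite{CF} observed numerically that the tangent and stable bundles collide at breakdown, at a rate linear in $K$. Pujals asked, specifically for the dissipative standard family with small $\la$, whether critical invariant circles occur on the boundary of the set of smooth ones; see \cite[Section 1.1]{GY}.

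The closest earlier result is due to Gaidashev and Yampolsky \cite{GY}; see also \cite{GL}. They use hyperbolicity of renormalization to obtain critical attracting circles for analytic maps when $\omega$ has a periodic continued fraction, with a smallness condition depending on $\omega$. Kong, Massetti and Wang \cite{KMW} prove that a $C^1$ graph of irrational frequency is as smooth as the map, and give analytic examples with non-$C^1$ graphs. Zhang and Zhou \cite{ZZ} bound the breakdown threshold from both sides at fixed drift. Smoothness and dissipation alone do not exclude wandering intervals: Hall \cite{Ha} constructed a smooth annulus map with an attracting Denjoy circle.

\subsection{Main results}
We answer the question for small $\la$ and all irrational frequencies at once.

\begin{Theorem}\label{T1}
Assume \eqref{H}. There are $\la_0>0$ and a function $\varepsilon(\la)$, tending to $0$ with $\la$ and depending only on $\phi$, such that the following holds for $0<\la<\la_0$.
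\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.5em]
\item For every irrational $\omega$ there are a number $K_c=K_c(\omega)=1+O(\la)$ and a Lipschitz function $a_\omega$ on $[0,K_c]$ such that $F_{a,K}$ has an invariant graph of frequency $\omega$ if and only if $K\le K_c$ and $a=a_\omega(K)$.
\item For $K=K_c$ this graph is not $C^1$. For $K<K_c$ it is $C^\infty$ and normally hyperbolic, and the minimal difference $\Theta(K)$ between the slopes of its tangent and stable lines satisfies
\[
|\la\Theta(K)-(K_c-K)|\le\varepsilon(\la)\,(K_c-K).
\]
\item There is an $\varepsilon(\la)$-Lipschitz function $\mathcal K:\R\to\R$ such that $F_{a,K}$ has no invariant graph, of any frequency, when $K>\mathcal K(a)$. An invariant graph of irrational frequency is smooth if $K<\mathcal K(a)$, and is not $C^1$ if $K=\mathcal K(a)$.
\end{enumerate}
\end{Theorem}

We call the graph at $K=K_c$ \emph{critical}. Let $p_n/q_n$ be the convergents of $\omega$, with $(p_{-1},q_{-1})=(1,0)$ and $q_0=1$. The second theorem extends the results of Yoccoz, Herman and \'Swi\k atek to the family \eqref{F}.

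\begin{Theorem}\label{T2}
Assume \eqref{H} and $0<\la<\la_0$. Let $\Gamma$ be an invariant graph of $F_{a,K}$ with irrational frequency $\omega$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.5em]
\item $\Gamma$ is the global attractor: it contains every bounded full orbit.
\item There is $C$, depending only on $\phi$, such that for all $x\in\R$ and $n\ge0$,
\begin{equation}\label{real}
C^{-1}\le\frac{|g^{2q_n}(x)-2p_n-x|}{|g^{-2q_n}(x)+2p_n-x|}\le C.
\end{equation}
The map $g$ is topologically conjugate to the rotation by $\omega$. The conjugacy is quasisymmetric if $\omega$ has bounded type.
\item If $\Gamma$ is critical, then it is not $C^1$ on any arc, the conjugacy is not bi-Lipschitz, and the conjugacy is quasisymmetric only if $\omega$ has bounded type.
\end{enumerate}
\end{Theorem}

\begin{Remark}
\rm These theorems answer Pujals' question in his family for every irrational frequency, and establish the linear law of \cite{CF} up to a factor $1\pm\varepsilon(\la)$. Our proof needs $\la$ to be small. We make no claim about the remaining values of $\la$, or about the universality of scaling constants.
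\end{Remark}

\subsection{A key ingredient: the Jacobi equation}
Set
\[
\Phi(x):=(1+\la)x+a+K\phi(x),\qquad b:=\Phi'.
\]
Orbits of \eqref{F} correspond to sequences with $x_{k+1}+\la x_{k-1}=\Phi(x_k)$, through $y_k=x_k-x_{k-1}$. Hence invariant graphs correspond to increasing degree-one lifts $g$ satisfying the Herman--Mather formula \cite{LC,SW,HLW}
\begin{equation}\tag{A}\label{A}
g+\la g^{-1}=\Phi,
\end{equation}
the graph being $y=x-g^{-1}(x)$. Such a $g$ is always bi-Lipschitz, so it has no critical point even at breakdown. We look for the critical point in the linearized recurrence instead.

That recurrence defines a positive Jacobi matrix along each orbit. Let $\theta(x)$ be the reciprocal of its diagonal Green function, and let $c$ minimize $\theta$. Near $c$, suitable truncations of $\theta$ are nearly quadratic, and they play the role of the derivative of a critical circle map. This yields a cross-ratio inequality, through a maximum principle for a random walk in the time variable. The inequality shows that returns to $c$ are slow, which allows the truncations to be lengthened.

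The inductive location of a critical point follows an idea of Benedicks and Carleson \cite{BC}; compare \cite{CLPY} for unicritical diffeomorphisms of the disk. The Green function estimate is in the spirit of the multiscale analysis of \cite{FSW}. The shortest-interval argument in Section~\ref{S5} is the classical one of \cite{He,Sw2}. No renormalization theory is used.

\vspace{1ex}
\noindent\textbf{Notation convention.} We write $x_k=g^k(x)$ and $h=g^{-1}$. The symbols $C$, $O(\cdot)$ and $\asymp$ involve constants depending only on $\phi$. A constant $\tau=\tau(\phi)$ will be fixed in Proposition~\ref{Pmain}. The letter $A$ denotes constants depending on $\phi$ and $\tau$, which may change from line to line. The symbol $o(1)$ denotes a quantity that tends to $0$ with $\la$ for fixed $\phi$ and $\tau$, uniformly in everything else. For example, $A^m\la^{m/10}=o(1)$ for $m\ge1$. From Section~\ref{S3} on, $\la$ is small and is chosen last.

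\section{\sc Regularity and continuation of invariant graphs}

\subsection{Comparison of graphs}
If an invariant graph exists, then \eqref{A} gives $b\ge0$, so $K\le1+\la$. Fix $M\ge2$ bounding $\|b\|_{C^3}$ for all $K\le2$. Since $g$ and $h$ are increasing, \eqref{A} also gives $\Lip(g)\le M$ and $\la\Lip(h)\le M$.

The next lemma is a variant of the area argument in \cite[Section 2.1]{HLW}.

\begin{Lemma}\label{Lcomp}
Let $g$ and $\tilde g$ solve \eqref{A} for the parameters $(a,K)$ and $(\tilde a,\tilde K)$. Then
\[
(1-\la)\int_0^1(g-\tilde g)_+\le\int_0^1(\Phi-\tilde\Phi)_+ .
\]
If $g$ and $\tilde g$ have the same irrational frequency, then $|a-\tilde a|\le\|\phi\|_{C^0}|K-\tilde K|$.
\end{Lemma}

\begin{proof}
The integrals of $(g-\tilde g)_+$ and $(\tilde h-h)_+$ both equal the area, per period, of the region $\{(x,x'):\tilde g(x)<x'<g(x)\}$. Since $g-\tilde g=\Phi-\tilde\Phi+\la(\tilde h-h)$, the inequality follows. If $\tilde\Phi>\Phi$, we get $\tilde g\ge g$. Then $\tilde h\le h$, and so $\tilde g>g$. Such maps cannot share an irrational rotation number. Thus $\tilde\Phi-\Phi$ vanishes somewhere when the frequencies agree.
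\end{proof}

In particular, the invariant graph is unique. By the Lipschitz bounds, the set of parameters admitting one is closed, and $g$ depends continuously on them. For $\la\le1/2$ and $\epsilon:=|a-\tilde a|+|K-\tilde K|\le1$, we have
\begin{equation}\label{holder}
\|g-\tilde g\|_{C^0}\le C\sqrt\epsilon .
\end{equation}

\subsection{Jacobi matrices}
An \emph{arc} is an interval $J=[x,y]\subset\R$ of length at most $3$. Points are regarded as degenerate arcs. Put $J_k=g^k(J)$ and $\ell_k=|J_k|\le3$. The \emph{potential} of $J$ is the sequence $\beta_k=\int_0^1b(x_k+t\ell_k)\,dt$. The Jacobi equation
\begin{equation}\tag{A$'$}\label{J}
v_{k+1}+\la v_{k-1}=\beta_kv_k
\end{equation}
has a positive solution. For $x<y$ take $v_k=\ell_k$. For a point, take a subsequential limit of the ratios $\ell_k/\ell_0$ for arcs shrinking to it.

For an interval $I\subset\Z$, let $\mathsf H_I$ be the symmetric tridiagonal matrix with diagonal $(\beta_k)_{k\in I}$ and off-diagonal entries $-\sqrt\la$. Let $D_I$ be its determinant. Set
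\[
D^+_k=D_{[1,k]},\quad D^-_k=D_{[-k,-1]},\quad D_0^\pm=1,\quad D_{-1}^\pm=0,\qquad v_k^+=v_k,\quad v_k^-=\la^kv_{-k}.
\]
For either sign, the sequences $v_k^\pm$ and $D^\pm_{k-1}$ satisfy \eqref{J} with potential $\beta_{\pm k}$ for $k\ge1$. Omitting the sign, we obtain $v_kD_k-v_{k+1}D_{k-1}=\la^kv_0$. Division and summation give
\begin{align}
D_n&=v_0v_{n+1}\sum_{i=0}^n\frac{\la^i}{v_iv_{i+1}},\label{red}\\
v_k&=D_{k-1}\Bigl(v_0\sum_{i=k}^n\frac{\la^i}{D_iD_{i-1}}+\frac{v_{n+1}}{D_n}\Bigr),\qquad 1\le k\le n+1.\label{tel}
\end{align}
By \eqref{red}, every $\mathsf H_I$ is positive definite. Also $D_k\le MD_{k-1}$ for $k\ge1$. Define
\[
\theta_{p,q}:=\beta_0-\sum_{i=1}^p\frac{\la^i}{D^-_iD^-_{i-1}}-\sum_{i=1}^q\frac{\la^i}{D^+_iD^+_{i-1}},\qquad \theta_m:=\theta_{m,m}.
\]
Using \eqref{tel} with $k=1$ and the equation at site $0$, we get
\begin{equation}\label{win}
\theta_{p,q}\,v_0=\frac{v_{q+1}}{D_q^+}+\frac{\la^{p+1}v_{-p-1}}{D_p^-}.
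\end{equation}
If $I\supset[-p,q]$ and $\mathsf G=\mathsf H_I^{-1}$, the same calculation for $v_i=\la^{i/2}\mathsf G(i,0)$ gives
\begin{equation}\label{green}
\theta_{p,q}\,\mathsf G(0,0)=1+\frac{\la^{(q+1)/2}}{D_q^+}\mathsf G(q+1,0)+\frac{\la^{(p+1)/2}}{D_p^-}\mathsf G(-p-1,0),
\end{equation}
where entries outside $I$ are zero. In particular, $\mathsf G(0,0)=1/\theta_{p,q}$ when $I=[-p,q]$.

The numbers $\theta_{p,q}$ are positive and decrease in $p$ and $q$. For a point $x$, put
\[
\theta(x):=\lim_{m\to\infty}\theta_m(x),\qquad \theta_*:=\inf_x\theta(x)\ge0.
\]
By \eqref{red} and \eqref{win}, every positive solution satisfies
\begin{equation}\label{res}
\theta=\frac1{R^+}+\frac1{R^-},\qquad R^\pm:=v_0^2\sum_{i\ge0}\frac{\la^i}{v_i^\pm v_{i+1}^\pm}.
\end{equation}

\subsection{Normal hyperbolicity}
The passage from $C^1$ to $C^\infty$ in the next lemma is contained in \cite{KMW}. We use the theorem of Hirsch, Pugh and Shub \cite[Theorem 4.1]{HPS}: a compact $r$-normally hyperbolic invariant manifold of a $C^r$ diffeomorphism is $C^r$, and persists under $C^1$-small perturbations.

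\begin{Lemma}\label{LNH}
An invariant graph of irrational frequency is $C^1$ if and only if $\theta_*>0$. In that case it is $C^\infty$ and normally hyperbolic, $\theta$ is continuous, and $\theta/\la$ is the difference between the slopes of the tangent and stable lines.
\end{Lemma}

\begin{proof}
Suppose the graph is $C^1$, and take $v_k=(g^k)'(x)$. Unique ergodicity and $\int_0^1(g^k)'=1$ imply that $k^{-1}\log v_k\to0$ uniformly as $|k|\to\infty$. Thus $R^-=\infty$, and $\theta=1/R^+$ is continuous and positive. The solution $s_k=v_k\sum_{i\ge k}\la^i/(v_iv_{i+1})$ defines a continuous invariant line field, whose slope differs from the tangent slope by $(g'-s_1/s_0)/\la=\theta/\la$. The tangential and normal rates are $1$ and $\la$. Hence the graph is $r$-normally hyperbolic for every $r$.

Conversely, suppose $\theta_*>0$. Since $\int_0^1(g^{-k})'=1$, for almost every $x$ the solution $v_k=(g^k)'(x)$ satisfies $\la^{k/4}v_{-k}\to0$. Then $R^-=\infty$, and \eqref{red} and \eqref{tel} give
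\[
\la h'(x)=t_1(x),\qquad t_k:=\sum_{i\ge k}\frac{\la^i}{D^-_iD^-_{i-1}}.
\]
Apply \eqref{win} and \eqref{red} at site $k$ of the reflected potential, to the solution $D^-_{i-1}$, which vanishes at site $0$. For every $x$ this gives $\la^{-k}(D_{k-1}^-)^2t_k\le1/\theta_*$. Hence $t_k\le(M/\theta_*)(t_k-t_{k+1})$. Since $t_1\le M$, the series converges uniformly. So $t_1$ is continuous and $h$ is $C^1$.
\end{proof}

\subsection{The first breakdown}\label{Sfirst}
Fix an irrational $\omega$. Let $\mathcal N$ be the set of $K\ge0$ for which some drift gives a $C^1$ graph of frequency $\omega$. It contains $0$, and it is relatively open. Indeed, such a graph persists, and by Lemma~\ref{Lcomp} its frequency crosses $\omega$ strictly as $a$ increases. The intermediate value theorem then supplies the drift for nearby $K$. Put
\[
K_c:=\sup\{K:[0,K]\subset\mathcal N\}\le2.
\]
By Lemma~\ref{Lcomp}, the drift $a_\omega(K)$ is unique and Lipschitz. As $K\uparrow K_c$, the graphs converge to an invariant graph of frequency $\omega$. It is not $C^1$, because $\mathcal N$ is open. Moreover,
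\begin{equation}\label{tozero}
\theta_*(K)\to0\qquad\text{as }K\uparrow K_c.
\end{equation}
Otherwise a uniform bound $\theta_m\ge\delta>0$ would pass to the limit along a sequence, contradicting Lemma~\ref{LNH}.

\section{\sc A priori bounds for smooth graphs}\label{S3}

In this section the invariant graph is smooth and has irrational frequency. All estimates are uniform in $a$, $K$ and $\omega$.

\subsection{Radii and orders}
Choose $c\in\R$ with $\theta(c)=\theta_*>0$. Define the \emph{radius} of a point and of an arc by
\[
r(x):=\max\{\sqrt{\theta_*},\dist(x,c+\Z)\},\qquad r(J):=\max_Jr.
\]
The \emph{order} of a number $r>0$ is the least integer $m\ge0$ with $r>\la^{(m+1)/10}$. Thus $r\le\la^{m/10}$ if $m\ge1$. The order of an arc is the order of its radius.

Along the orbit of $c$, the diagonal entries of every $\mathsf H_I^{-1}$ are at most $1/\theta_*$. By positive definiteness, so are the absolute values of all its entries. Letting $I$ exhaust $\Z$ in \eqref{green}, we obtain
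\begin{equation}\label{atc}
\theta_*\le\theta_m(c)\le\theta_*+\frac{2\la^{(m+1)/2}}{\min_\pm D_m^\pm(c)}.
\end{equation}
In particular,
\begin{equation}\label{b0}
\theta_*\le b(0)\le b(c)\le\theta_*+2\sqrt\la.
\end{equation}
If $K\le1/2$, both $b$ and $r$ are comparable to $1$. If $K\ge1/2$, then \eqref{H} gives $b(x)\asymp b(0)+\dist(x,\Z)^2$, and \eqref{b0} gives $\dist(c,\Z)=O(\la^{1/4})$. In either case,
\begin{equation}\label{ord0}
\theta_0(J)\asymp\max_Jb\asymp r(J)^2\qquad\text{for arcs of order }0.
\end{equation}

Let $r_1>0$ be a small constant depending only on $\phi$. If $\theta_*\le r_1^2$, then $K\ge1/2$, and $\kappa:=b''(c)/2\asymp1$. Fix $c_0>0$, depending only on $\phi$, below the lower constant in \eqref{ord0} and below all the possible values of $\frac12\min\{1,\kappa/4\}$. Call an order $m$ \emph{good} if every arc $J$ of that order satisfies
\begin{equation}\label{good}
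\theta_m(J)\ge c_0r(J)^2,\qquad \theta_m(J)D_m^\pm(J)\ge\la^{(m+1)/4}.
\end{equation}
By \eqref{ord0}, the order $0$ is good.

\begin{Lemma}\label{Ldet}
If $J_k$ has good order for every $k\in I$, then
\[
D_I(J)\ge\prod_{k\in I}\frac{c_0}2\,r(J_k)^2.
\]
\end{Lemma}

\begin{proof}
Let $k$ maximize the diagonal of $\mathsf G=\mathsf H_I^{-1}$, and let $m$ be the order of $J_k$. Apply \eqref{green} at site $k$ with the window $[k-m,k+m]\cap I$. Shortening a side of the window increases $\theta_{p,q}$ and removes the corresponding boundary term. By \eqref{good},
\[
\theta_m(J_k)\mathsf G(k,k)\le1+2\la^{1/4}\theta_m(J_k)\mathsf G(k,k).
\]
Thus $\mathsf G(k,k)\le2/(c_0r(J_k)^2)$. If $i\in I$ minimizes $r(J_i)$, it follows that $\mathsf G(i,i)\le2/(c_0r(J_i)^2)$. By Cramer's rule, $D_I=D_{I'}D_{I''}/\mathsf G(i,i)$, where $I'$ and $I''$ are the two parts of $I\setminus\{i\}$. Induction on the length of $I$ completes the proof.
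\end{proof}

\subsection{The quadratic shape of $\theta_m$}
For $\tau\ge2$, consider the slow recurrence condition
\begin{equation}\tag{$S_N$}\label{S}
\max\{r(x),r(x_k)\}\ge(\tau k)^{-\tau}\qquad\text{for all }x\in\R,\ 0<k<N.
\end{equation}
Under \eqref{S}, among $n+1\le N$ consecutive points of an orbit, at most $1+n\tau s^{1/\tau}$ have radius less than $s$. Integrating this bound in $\log(1/s)$ gives
\begin{equation}\label{prod}
{\prod}'\min\{1,r(x_k)\}\ge e^{-\tau^2n},
\end{equation}
where the prime omits one point of smallest radius. Call an order $m$ \emph{admissible} if $m=0$ or $2m+2\le N$.

\begin{Lemma}\label{Lloc}
Assume \eqref{S}. Then every admissible order is good. Moreover, let $r\in[\sqrt{\theta_*},r_1]$ have admissible order $m$. Let $J=[x,y]\subset[c-r,c+r]$ and $\ell=y-x$. With $\nu=r+o(1)$, we have
\begin{align}
\theta_m(x)&=\theta_*+\kappa(x-c)^2+O(\nu r^2),\label{qa}\\
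\theta_m(y)-\theta_m(x)&=\ell\,[\kappa(x+y-2c)+O(\nu r)],\label{qb}\\
\theta_m(J)&=\tfrac12\bigl(\theta_m(x)+\theta_m(y)\bigr)-\tfrac\kappa6\ell^2+O(\nu\ell^2+A^mr^2\ell).\label{qc}
\end{align}
If $m\ge1$, the following also hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.5em]
\item For $|z-c|\le1$ and $1\le|k|\le m$, we have $|z_k-c_k|\le A^{|k|}(|z-c|+r)$.
\item Regard $\Sigma:=\beta_0-\theta_m$ as a function of $(\beta_k)_{1\le|k|\le m}$. For potentials within $A^mr$ of the potential of $c$ at these sites, and $1\le|k|,|l|\le m$,
\[
D^\pm_{|k|}\ge A^{-|k|},\qquad|\partial_k\Sigma|\le(A\la)^{|k|},\qquad|\partial_k\partial_l\Sigma|\le(A\la)^{\max\{|k|,|l|\}}.
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
For $m=0$, the three formulas follow from Taylor's theorem, \eqref{b0} and $b'(c)=O(\la^{1/4})$. Let $m\ge1$, and assume inductively that all smaller orders are good. Nothing else is carried over from the smaller orders, so the constants below do not depend on $m$.

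\medskip
\noindent\textit{Step 1. Shadowing.}
Let $J'$ be the arc between $c$ and $z$, possibly a point. Since $c$ minimizes the radius, \eqref{S} gives
\[
r(J'_{\pm k})\ge r(c_{\pm k})\ge(\tau k)^{-\tau}>\la^{m/10},\qquad 1\le k\le2m+1.
\]
These arcs have order less than $m$. Lemma~\ref{Ldet} and \eqref{prod} therefore give $D_k^\pm(J')\ge A^{-k}$ for $k\le2m+1$. By \eqref{tel} with $n=2m+1$,
\[
|J'_{-k}|\le A^k|J'|+A^m\la^{2m+2-k}\le A^k(|J'|+r),\qquad 1\le k\le m.
\]
Also $|J'_k|\le M^k|J'|$. This proves (i).

The polynomial $D_k^\pm$ and its derivatives of order at most two are bounded by $A^k$. Since $r\le\la^{m/10}$, the lower bound for $D_k^\pm(c)$ survives a change of the potential by $A^mr$, at the cost of a factor $2$. The $i$th term of each sum in $\Sigma$ carries the factor $\la^i$ and involves only sites $k$ with $|k|\le i$. This proves (ii). By \eqref{atc}, we also have $\theta_m(c)=\theta_*+o(1)r^2$.

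\medskip
\noindent\textit{Step 2. Expansion along $J$.}
For $1\le k\le m$, put
\[
\zeta_k:=D^+_{k-1}\sum_{i=k}^m\frac{\la^i}{D_i^+D^+_{i-1}},\qquad
\zeta_{-k}:=\la^{-k}D^-_{k-1}\sum_{i=k}^m\frac{\la^i}{D_i^-D^-_{i-1}}.
\]
By Step 1, $0\le\zeta_k(J)\le A^{|k|}$ and $|\zeta_k(J)-\zeta_k(c)|\le A^{|k|}r$. Both terms on the right of \eqref{win} are positive. Hence \eqref{tel} gives
\[
\ell_k=\zeta_k(J)\ell+e_k,\qquad 0\le e_k\le(A/\la)^{|k|}\theta_m(J)\ell.
\]
Let $E$ stand for a bound of the form $A^m\theta_m(J)\ell$, so that $E=o(1)\theta_m(J)$. Since $e_k\le\ell_k\le1$, summing over $1\le|k|\le m$ gives
\begin{equation}\label{sums}
\sum(A\la)^{|k|}e_k\le E,\qquad\sum(A\la)^{|k|}\ell_k^2\le o(1)\ell^2+E.
\end{equation}

For a sequence $(z_k)$, let $\Xi(z):=\Sigma((b(z_k))_k)$. On the segment joining the sequences $(x_k)$ and $(y_k)$, (i) and (ii) give $|\partial_k\Xi(z)-\partial_k\Xi(c)|\le(A\la)^{|k|}r$. Put $\eta:=b'(c)-\sum\partial_k\Xi(c)\zeta_k(c)$. Integration along this segment yields
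\begin{equation}\label{qb'}
\theta_m(y)-\theta_m(x)=\ell\,[\eta+\kappa(x+y-2c)+o(1)r]+O(E).
\end{equation}
The potential of $J$ at site $k$ differs from $\frac12(b(x_k)+b(y_k))$ by $O(\ell_k^2)$. At site $0$, the difference is $-(\kappa/6+O(r))\ell^2$. By (ii) and \eqref{sums},
\begin{equation}\label{qc'}
\theta_m(J)=\tfrac12\bigl(\theta_m(x)+\theta_m(y)\bigr)-\bigl(\tfrac\kappa6+o(1)\bigr)\ell^2+O(E).
\end{equation}

\medskip
\noindent\textit{Step 3. The linear term is negligible.}
By \eqref{qc'}, $E=o(1)(\theta_m(x)+\theta_m(y))$. Apply \eqref{qb'} to the arc between $c$ and a point $z$ with $|z-c|\le r$. Since $\theta_*\le r^2$, we obtain
\[
(1+o(1))\theta_m(z)=\theta_*+\eta(z-c)+\kappa(z-c)^2+o(1)r^2.
\]
But $\theta_m(z)\ge\theta_*$ for all such $z$, which forces $\eta=o(1)r$. This proves \eqref{qa}. It follows that $E\le A^mr^2\ell$, and \eqref{qb} and \eqref{qc} follow.

Finally, an arc of order $m$ has an integer translate in $[c-r,c+r]$ with $r=r(J)$. By \eqref{qa} and \eqref{qc}, $\theta_m(J)$ equals $\theta_*+o(1)r^2$ plus the mean of $\kappa(t-c)^2$ over $J$. That mean is at least $\frac\kappa4\max_J(t-c)^2$. Thus $\theta_m(J)\ge c_0r^2$. Together with $D_m^\pm\ge A^{-m}$ and $r^2>\la^{(m+1)/5}$, this proves \eqref{good}.
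\end{proof}

The following consequence replaces negativity of the Schwarzian derivative. Call an arc $J$ \emph{exceptional} if it meets $c+\Z$ or if $r(J)\le C_1\sqrt{\theta_*}$, where $C_1$ is a large constant depending only on $\phi$.

\begin{Lemma}\label{Lneg}
Assume \eqref{S}. Let $J=[x,y]$ have length $\ell$, radius $r$ and admissible order $m$. For $T\ge0$,
\[
\frac{(\theta_m(x)+T)(\theta_m(y)+T)}{(\theta_m(J)+T)^2}\le1+CA^m\ell+\frac{C\ell^2}{r^2+T}.
\]
The last term can be omitted if $T=0$ and $J$ is not exceptional.
\end{Lemma}

\begin{proof}
If $r>r_1$, then $m=0$ and $\theta_0(J)\ge c_0r_1^2$, so the ratio is at most $1+C\ell$. Suppose $r\le r_1$, and translate $J$ into $[c-r,c+r]$. Let $S$ be the mean of $\theta_m(x)$ and $\theta_m(y)$. The numerator is at most $(S+T)^2$, so the first assertion follows from \eqref{qc} and \eqref{good}.

Put $u=\frac12(x+y)-c$. Using $S^2-\theta_m(J)^2\le2S(S-\theta_m(J))$ and \eqref{qa}--\eqref{qc}, we find
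\[
\theta_m(x)\theta_m(y)-\theta_m(J)^2\le\kappa\ell^2\Bigl[\frac{\theta_*+\kappa u^2+\kappa\ell^2/4}3-\kappa u^2+O(\nu r^2)\Bigr]+O(A^mr^4\ell).
\]
If $J$ is not exceptional, then $\ell\le2|u|$ and $r\le2|u|$. The bracket is then at most $\theta_*/3-\kappa r^2/12+O(\nu r^2)$. This is negative when $C_1$ is large and $r_1$, $\la$ are small.
\end{proof}

\subsection{The cross-ratio inequality}

\begin{Proposition}\label{Pcr}
Assume \eqref{S}. Let $J=[x,y]$ be an arc and let $1\le n\le q$, with $|J|\ge\la^{q/2}$. Suppose that the arcs $J_i$, $-q<i<n$, have admissible orders $m_i$ and cover each point of $\T$ at most $80$ times. Then
\begin{equation}\label{cr}
\frac{(g^n)'(x)\,(g^n)'(y)}{(y_n-x_n)^2}\le\frac{C}{(y-x)^2}.
\end{equation}
If $m_0<n$, the right side can be multiplied by $\gamma:=\theta_{m_0}(x)\theta_{m_0}(y)/\theta_{m_0}(J)^2$. The constant $C$ does not depend on $\tau$.
\end{Proposition}

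\begin{proof}
Put $r_i=r(J_i)$ and $w_i=\sqrt{(g^i)'(x)(g^i)'(y)}/\ell_i$. We must bound $w_n/w_0$.

\medskip
\noindent\textit{Step 1. An inequality at each site.}
For $-q<i<n$, let
\[
m_i'=\min\{m_i,n-i-1\},\qquad i^+=i+m_i'+1,\qquad i^-=i-m_i-1.
\]
Write $\theta_{m_i,m_i'}(J_i)=\theta_{m_i}(J_i)+T_i$. Call $i$ \emph{truncated} if $n-i\le m_i$. In that case $i^+=n$ and $T_i\ge(\la/M^2)^{n-i}$. Otherwise $T_i=0$. By \eqref{win}, the positive numbers
\[
p(i,i^+):=\frac{\ell_{i^+}}{\ell_i\,\theta_{m_i,m_i'}(J_i)\,D^+_{m_i'}(J_i)},\qquad
p(i,i^-):=\frac{\la^{m_i+1}\ell_{i^-}}{\ell_i\,\theta_{m_i,m_i'}(J_i)\,D^-_{m_i}(J_i)}
\]
have sum $1$.

Write \eqref{win} with the same window at the points $x_i$ and $y_i$, for the solutions $(g^k)'(x)$ and $(g^k)'(y)$. Multiply the two identities and apply the Cauchy--Schwarz inequality. By Lemma~\ref{Lloc}(i) and (ii), the determinants and the term $T_i$ for either endpoint differ from those for $J_i$ by a relative error of at most $A^{m_i}\sum_{1\le|k|\le m_i}\ell_{i+k}=o(1)$. Lemma~\ref{Lneg} now gives
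\begin{equation}\label{super}
e^{\epsilon_i}w_i\ge p(i,i^+)w_{i^+}+p(i,i^-)w_{i^-},\qquad
\epsilon_i:=CA^{m_i}\sum_{|k|\le m_i}\ell_{i+k}+C\epsilon_i'.
\end{equation}
Here $\epsilon_i'=\ell_i^2/(r_i^2+T_i)$ if $i$ is truncated or $J_i$ is exceptional, and $\epsilon_i'=0$ otherwise. If $m_0<n$, then \eqref{super} also holds at $i=0$ with $C\sqrt\gamma$ in place of $e^{\epsilon_0}$.

\medskip
\noindent\textit{Step 2. The errors have bounded sum.}
For the sites of order $0$, we use $\sum\ell_i\le80$. Fix $m\ge1$ and $|k|\le m$. The arcs $J_{i+k}$ with $m_i=m$ cover each point at most $80$ times. By Lemma~\ref{Lloc}(i), they lie within $A^m\la^{m/10}$ of $c_k+\Z$. Summing over $k$ and $m$, we see that the first terms of $\epsilon_i$ at sites of positive order add up to $o(1)$.

We always have $\ell_i\le6r_i$. At most $80$ arcs meet $c+\Z$, and those with $r_i\le C_1\sqrt{\theta_*}$ have total length $O(\sqrt{\theta_*})$. So the exceptional arcs contribute $O(1)$.

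If there are truncated sites, let $j$ be the first one and put $s=n-j$. Then $r_j\le\la^{s/10}$, and $j$ contributes $O(1)$. For any other truncated site $i$, condition \eqref{S} gives
\[
\la^{(n-i)/10}\ge r_i\ge(\tau s)^{-\tau}>\la^{s/100}.
\]
Hence $n-i<s/10$. Since $\ell_i\le2M^s\la^{s/10}$, we get $\epsilon_i'\le\ell_i^2/T_i\le A^s\la^{s/10}$. There are at most $s$ such sites, so they contribute $o(1)$. Altogether, $\sum\epsilon_i\le C$.

\medskip
\noindent\textit{Step 3. A random walk.}
Consider the Markov chain with transition probabilities $p$. Start it at $0$, and stop it on reaching $n$ or a site $i\le-q$. Write
\[
p(i,i')=Q(i,i')\,\frac{\la^{-i'/2}\ell_{i'}}{\la^{-i/2}\ell_i}.
\]
For $i'\ne n$, \eqref{good} gives $Q(i,i')\le\la^{|i-i'|/4}$. Hence, for $i'\ne n$, the sum of the products of $Q$ over all paths from $i$ to $i'$ is at most
\[
\la^{|i-i'|/5}\sum_{t\ge0}(2\la^{1/20})^t\le2\la^{|i-i'|/5}.
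\]
Taking $i=i'$ shows that each site is visited at most twice on average. In particular, the chain stops almost surely. The probability that it stops at a site $i\le-q$ is at most
\[
\sum_{i\le-q}2\la^{|i|/5}\la^{|i|/2}\,\frac3{\ell_0}\le12\la^{q/5}\le\frac14.
\]

Let $Z$ be the sum of the $\epsilon_i$ along the trajectory before it stops. Step 2 gives $\mathbb EZ\le C$. With probability at least $1/2$, the chain stops at $n$ and $Z\le4\mathbb EZ$. Iterating \eqref{super}, we conclude that
\[
w_0\ge w_n\,\mathbb E\bigl[e^{-Z}\mathbf 1_{\{\text{stops at }n\}}\bigr]\ge C^{-1}w_n.
\]
Using the alternative form of \eqref{super} at the first step gives the factor $\gamma$.
\end{proof}

\subsection{Closing the induction}
Let $\mu$ be the invariant measure, lifted to $\R$, and put $\delta_n=|q_n\omega-p_n|$. Let $I_n(x)$ be the arc between $x$ and $g^{q_n}(x)-p_n$. By Denjoy's theorem, an arc contains some $I_n(x)$ exactly when its measure is at least $\delta_n$. We use three standard facts about rotations.
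\begin{itemize}[leftmargin=2em]
\item If $0<k<q_{n+1}$, then $\dist(k\omega,\Z)\ge\delta_n$.
\item Any $q_{n+1}$ consecutive iterates of an arc of measure at most $j\delta_n$ cover each point of $\T$ at most $j+1$ times.
\item Any $q_n+q_{n+1}$ consecutive iterates of $I_n(x)$ cover $\T$.
\end{itemize}
Define $\Delta_n:=\min_xr(I_n(x))$ for $n\ge-1$. This sequence is nonincreasing, and $\Delta_{-1}\ge1/2$.

\begin{Proposition}\label{Pmain}
There are $\sigma>0$ and $\tau\ge2$, depending only on $\phi$, such that for small $\la$,
\begin{equation}\label{delta}
\Delta_{n+1}\ge\sigma\Delta_n\qquad\text{for all }n\ge-1,
\end{equation}
and \eqref{S} holds for every $N$.
\end{Proposition}

\begin{proof}
Let $\sigma\le1/36$ be chosen below, and set $\tau=2+2\log_2(1/\sigma)$. Assume inductively that $\Delta_l\ge\sigma^{l+1}/2$ for $l\le n$. Put $q=q_{n+1}$ and $\rho=\Delta_n$.

Suppose $q_l\le k<q_{l+1}$ with $0\le l\le n$. Any arc joining $x$ to a translate of $x_k$ has measure at least $\delta_l$. Therefore
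\begin{equation}\label{sep}
\max\{r(x),r(x_k)\}\ge\Delta_l\ge\rho.
\end{equation}
Since $q_l\ge2^{(l-1)/2}$, we have $\Delta_l\ge(\tau k)^{-\tau}$. Thus \eqref{S} holds with $N=q$. Likewise, $\rho\ge(\tau q)^{-\tau}$.

Suppose now that $s:=\Delta_{n+1}<\sigma\rho$. Then $\sqrt{\theta_*}\le s$ and $\rho\le1/2$. The maps $G=g^q-p_{n+1}$ and $H=g^{q_n}-p_n$ move points in opposite directions. Assume $G>\mathrm{Id}>H$; the other case is symmetric. Choose $x^*$ with $[x^*,Gx^*]\subset[c-s,c+s]$. Since $G(x^*+4s)>x^*+4s$, there is a first point $x\in[x^*,x^*+4s]$ with $G'(x)\ge1/2$. It satisfies
\[
c-s\le x<Gx\le c+3s.
\]
As $r(I_n(x))\ge\rho$, we have $Hx\le c-\rho$.

Put $y'=G^{-1}Hx$ and $y''=c-\rho/4$. For $y\in[y',y'']$, consider the arc $J=[y,x]$. Its measure is at most $2\delta_n$, and its length is at least $\rho/8\ge\la^{q/2}$. Moreover, $r(J)\ge\rho/4$, and \eqref{sep} gives $r(J_i)\ge\rho$ for $0<|i|<q$. Since $\rho\ge(\tau q)^{-\tau}$, each of these arcs has order $0$ or an order $m$ with $2m+2\le q$. So Proposition~\ref{Pcr} applies to $g^q$ on $J$, including the factor $\gamma$.

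We claim that $\theta_{m_0}(x)\le Cs^2+o(1)r(J)^2$. For $m_0\ge1$, this is \eqref{qa}. For $m_0=0$, it follows from \eqref{b0} and $b(x)\le Cb(c)+C(x-c)^2$, which holds because $b\ge0$ and $b''$ is bounded. Also $\theta_{m_0}(y)\le Cr(J)^2$. Thus $\gamma\le C\sigma^2+o(1)$, and for small $\la$,
\[
\frac{G'(y)}{(Gx-Gy)^2}\le\frac{C\sigma^2}{(x-y)^2},\qquad y\in[y',y''].
\]
Integration gives
\[
\frac1{Gx-Gy''}-\frac1{Gx-Hx}\le\frac{C\sigma^2}{x-y''}\le\frac{8C\sigma^2}{\rho}.
\]
On the other hand, $Gx-Gy''\le c+3s-y''\le\rho/3$ and $Gx-Hx\ge\rho/2$. So the left side is at least $1/\rho$. The constant $C$ does not depend on $\tau$, so we can fix $\sigma$ with $8C\sigma^2<1$. This is a contradiction, and the induction is complete.
\end{proof}

Consequently, all orders are admissible and good.

\section{\sc Proof of Theorem \ref{T1}}

\subsection{Variation of the minimal angle}

\begin{Lemma}\label{Lpar}
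Suppose that $F_{a,K}$ has a smooth invariant graph of irrational frequency, and that $F_{\tilde a,\tilde K}$ has any invariant graph. With $\epsilon=|a-\tilde a|+|K-\tilde K|$,
\[
\tilde\theta_*\le\theta_*+K-\tilde K+o(1)(\epsilon+\theta_*).
\]
\end{Lemma}

\begin{proof}
Let $r=\sqrt{\epsilon+\theta_*}$, and let $m$ be its order. If $m=0$, the assertion follows from \eqref{b0} and $\tilde\theta_*\le\tilde b(0)=b(0)+K-\tilde K$. Assume $m\ge1$. Put $\tilde x_k=\tilde g^k(c)$ and $u_k=\tilde x_k-c_k$.

Let $(z_k)$ be the $g$-orbit with $z_{-m-1}=\tilde x_{-m-1}$. By \eqref{holder}, $|z_k-\tilde x_k|\le A^mr$ for $-m-1\le k\le0$. In particular, $|z_0-c|\le A^mr$. Lemma~\ref{Lloc}(i) gives $|u_{-k}|\le A^mr$ for $k\le m$. Monotonicity gives $|u_{-m-1}|\le1$.

We now improve this bound. We have
\[
u_{k+1}+\la u_{k-1}=\beta_ku_k+f_k,\qquad \beta_k=\int_0^1b(c_k+tu_k)\,dt,\qquad f_k=O(\epsilon).
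\]
By Lemma~\ref{Lloc}(ii), the determinants $D_k=D_k^-$ of this potential satisfy $D_k\ge A^{-k}$ for $k\le m$. Put $\hat u_k=\la^ku_{-k}$ and $W_k=\hat u_kD_k-\hat u_{k+1}D_{k-1}$. Then $W_0=0$ and $W_k=\la W_{k-1}-\la^kf_{-k}D_{k-1}$. Hence $|W_k|\le(A\la)^k\epsilon$. Dividing by $D_kD_{k-1}$ and summing, we obtain
\[
\la^k|u_{-k}|\le(A\la)^k\epsilon+A^m\la^{m+1},\qquad1\le k\le m.
\]
Since $u_0=0$, the recurrence then gives $|u_k|\le A^kr^2$ for $1\le k\le m$.

The potentials $\tilde b(\tilde x_k)$ and $b(c_k)$ differ by $O(\epsilon+|u_k|)$. By Lemma~\ref{Lloc}(ii), the corresponding values of $\Sigma$ differ by $o(1)r^2$. At site $0$, the potentials differ by $(\tilde K-K)\phi'(c)=K-\tilde K+o(1)\epsilon$. Therefore
\[
\tilde\theta_*\le\tilde\theta_m(c)=\theta_m(c)+K-\tilde K+o(1)r^2=\theta_*+K-\tilde K+o(1)r^2.\qedhere
\]
\end{proof}

\subsection{Uniqueness of the threshold}
Fix $\omega$, let $K_c$ be as in Section~\ref{Sfirst}, and put $a_c=a_\omega(K_c)$. Let $K\uparrow K_c$ in Lemma~\ref{Lpar} and use \eqref{tozero}. For some $\varepsilon_0=o(1)$, every invariant graph at any parameter $(\tilde a,\tilde K)$ satisfies
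\begin{equation}\label{cone}
\tilde\theta_*+\tilde K-K_c\le\varepsilon_0\bigl(|\tilde a-a_c|+|\tilde K-K_c|\bigr).
\end{equation}
If its frequency is $\omega$, Lemma~\ref{Lcomp} bounds the right side by $o(1)|\tilde K-K_c|$. As $\tilde\theta_*\ge0$, this excludes $\tilde K>K_c$. Next, \eqref{atc} with $m=1$ and $D_1^\pm(c)\ge A^{-1}$ give
\[
0\le1+\la-K\le b(c)\le\theta_*+A\la\qquad\text{for }K<K_c.
\]
Hence $K_c=1+O(\la)$. This proves (i).

For $K<K_c$, \eqref{cone} gives $\theta_*(K)\le(1+o(1))(K_c-K)$. Applying Lemma~\ref{Lpar} with the critical graph as the second graph gives $\theta_*(K)\ge(1-o(1))(K_c-K)$. Together with Lemma~\ref{LNH} and Section~\ref{Sfirst}, this proves (ii).

\subsection{The critical line}
Considering the two signs of $\tilde K-K_c$ in \eqref{cone}, we find
\[
\tilde K+\tfrac12\tilde\theta_*\le K_c+2\varepsilon_0|\tilde a-a_c|.
\]
Define the $2\varepsilon_0$-Lipschitz function
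\[
\mathcal K(a):=\inf_{\omega\notin\mathbb Q}\bigl\{K_c(\omega)+2\varepsilon_0|a-a_\omega(K_c(\omega))|\bigr\}.
\]
Every invariant graph satisfies $K\le\mathcal K(a)-\theta_*/2$. In particular, smooth graphs of irrational frequency lie strictly below the line. For a critical graph, the definition also gives $\mathcal K(a)\le K$, so equality holds. By (i) and (ii), every graph of irrational frequency is smooth or critical. This proves (iii).\qed

\section{\sc Proof of Theorem \ref{T2}}\label{S5}

By Theorem~\ref{T1}, $\Gamma$ is either smooth or a uniform limit of smooth graphs of the same frequency. In the second case, pass to a subsequence along which the points $c$ converge, and put $r(x)=\dist(x,c+\Z)$. The inequality of Lemma~\ref{Ldet} passes to the limit, as do \eqref{prod} and \eqref{delta}. So these three estimates hold in both cases.

\subsection{The global attractor}
Let $(x_k)$ correspond to a bounded full orbit of $F_{a,K}$, not assumed to lie on $\Gamma$. Put $u_k=x_{k+1}-g(x_k)$ and $\delta=\sup|u_k|<\infty$. By \eqref{A},
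\[
u_k=\la\bigl(h(x_k)-h(g(x_{k-1}))\bigr).
\]
Thus $|u_k|\le M|u_{k-1}|$ and $|u_k|\le\la(|u_{k-1}|+1)$, so $\delta\le2\la$. Suppose $\delta>0$, and choose $n\ge3$ with $\la^n\le\delta^3<\la^{n-1}$.

Let $(z_k)$ be the $g$-orbit with $z_{-2n-2}=x_{-2n-2}$. Then $|z_k-x_k|\le A^n\delta$ on $[-2n-2,0]$. Choose $t\in\{0,-n-1\}$ so that $I=[t-n,t-1]$ avoids the time omitted in \eqref{prod} for this segment of $(z_k)$. Let $(y_k)$ be the $g$-orbit with $y_t=x_t$. By Lemma~\ref{Ldet} and \eqref{prod}, the arc between $y$ and $z$ has $D_I\ge A^{-n}$.

The difference $d_k=x_k-y_k$ solves \eqref{J} with a potential that differs from the potential of this arc by at most $A^n\delta$ on $I$. Since $\delta<\la^{2n/9}$, its determinant $D$ on $I$ also satisfies $D\ge A^{-n}$. Now $d_t=0$ and $d_{t+1}=u_t$, so
\[
|u_t|\,D=\la^{n+1}|d_{t-n-1}|\le2\la^{n+1}.
\]
It follows that
\[
|u_0|\le M^{n+1}|u_t|\le\la^{n/2}\le\delta^{3/2}\le\delta/2.
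\]
The same argument applies at every time, contradicting the definition of $\delta$. Hence $u\equiv0$ and the orbit lies on $\Gamma$. This proves (i).

\subsection{Real bounds}
It suffices to prove \eqref{real} for smooth graphs. Put $H=g^{q_n}-p_n$ and $q=10q_{n+1}$. The first $2q_{n+1}$ iterates of any $I_n(x)$ cover $\T$, and $\Lip(g)\le M$. Hence $|I_n(x)|\ge\la^{q/2}$.

Let $z^*$ minimize $|I_n(\cdot)|$, and take $z=g^{-k}(z^*)$ with $0\le k\le q$. Let $U=I_n(z)$, and let $L$ and $R$ be its left and right neighbours among $I_n(H^{\pm1}z)$. For $k\ge1$, Proposition~\ref{Pcr} applies to $g^k$ on every arc $[x,y]$ with $x\in L$ and $y\in R$. Put
\[
\chi:=\int_L\int_R\frac{dy\,dx}{(y-x)^2}=\log\Bigl(1+\frac{|L||R|}{|U|(|L|+|U|+|R|)}\Bigr).
\]
For the images of the three arcs under $g^k$, this quantity is at least $\log(4/3)$, because the middle image is the shortest. Integrating \eqref{cr} gives $\chi\ge C^{-1}$. Therefore $|L|,|R|\ge C^{-1}|U|$.

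If $4q_{n+1}\le k\le6q_{n+1}$, this estimate applies at all the points $H^jz$ with $|j|\le3$. So the arcs $I_n(H^jz)$, $|j|\le3$, have comparable lengths. Modulo $1$, every $x$ belongs to $I_n(z)$ for some such $k$. The interval between $x$ and $H^2x$ then contains one of these arcs and is covered by three of them. The same holds for the interval between $x$ and $H^{-2}x$. This proves \eqref{real}.

\subsection{The conjugacy}
Suppose that the semiconjugacy of $g$ to the rotation has a nontrivial fibre $[x,x']$. Along the $n$ for which $H>\mathrm{Id}$, we have $H^2x>x'$, whereas $H^{-2}x\to x$. This contradicts \eqref{real}. Hence there is a homeomorphism $\psi$ with $g(\psi(t))=\psi(t+\omega)$. By \eqref{real},
\[
\psi(t+2\delta_n)-\psi(t)\asymp\psi(t)-\psi(t-2\delta_n)\qquad\text{for all }t\in\R,\ n\ge0.
\]
If $\omega$ has bounded type, the ratios $\delta_{n-1}/\delta_n$ are bounded. Every $s\in(0,1]$ lies in some $[2\delta_n,2\delta_{n-1}]$. A bounded number of applications of the last estimate then compares $\psi(t+s)-\psi(t)$ with $\psi(t)-\psi(t-s)$. Thus $\psi$ is quasisymmetric, and (ii) is proved.

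Now let $\Gamma$ be critical. If it were $C^1$ on an arc, invariance and minimality would make it $C^1$ everywhere, contrary to Theorem~\ref{T1}.

If $\psi$ were bi-Lipschitz, all the derivatives $(g^k)'$ would be bounded below by one positive constant. By \eqref{res}, $\theta$ would be bounded away from zero almost everywhere. As a decreasing limit of continuous functions, $\theta$ is upper semicontinuous, so we would have $\theta_*>0$. This contradicts Lemma~\ref{LNH}.

Finally, suppose that $\psi$ is quasisymmetric. Then there is an increasing function $\eta$, with $\eta(t)\to0$ as $t\to0$, such that $|J'|\le\eta(\mu(J')/\mu(J))\,|J|$ for intersecting arcs with $\mu(J')\le\mu(J)$. Take $J=[c-\Delta_n,c+\Delta_n]$ and $J'=I_{n+1}(c)$. We have $\mu(J)\ge\delta_n$ and $|J'|\ge\Delta_{n+1}$. By \eqref{delta},
\[
\sigma\le2\eta(\delta_{n+1}/\delta_n).
\]
Hence the ratios $\delta_n/\delta_{n+1}$ are bounded, and $\omega$ has bounded type. This proves (iii).\qed

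\begin{thebibliography}{99}

\bibitem{BC} M. Benedicks and L. Carleson, \emph{The dynamics of the H\'enon map}, Ann. of Math. 133 (1991), 73--169.

\bibitem{BBJ} T. Bohr, P. Bak and M. H. Jensen, \emph{Transition to chaos by interaction of resonances in dissipative systems. II}, Phys. Rev. A 30 (1984), 1970--1981.

\bibitem{CF} R. Calleja and J.-Ll. Figueras, \emph{Collision of invariant bundles of quasi-periodic attractors in the dissipative standard map}, Chaos 22 (2012), 033114.

\bibitem{CLPY} S. Crovisier, M. Lyubich, E. Pujals and J. Yang, \emph{Renormalization of unicritical diffeomorphisms of the disk}, arXiv:2401.13559.

\bibitem{FKS} M. Feigenbaum, L. Kadanoff and S. Shenker, \emph{Quasiperiodicity in dissipative systems: a renormalization group analysis}, Phys. D 5 (1982), 370--386.

\bibitem{FSW} J. Fr\"ohlich, T. Spencer and P. Wittwer, \emph{Localization for a class of one dimensional quasi-periodic Schr\"odinger operators}, Comm. Math. Phys. 132 (1990), 5--25.

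\bibitem{GL} D. Gaidashev and D. Lilja, \emph{Universality but no rigidity for two-dimensional perturbations of almost commuting pairs}, arXiv:2204.02775.

\bibitem{GY} D. Gaidashev and M. Yampolsky, \emph{Renormalization of almost commuting pairs}, Invent. Math. 221 (2020), 203--236; arXiv:1604.00719.

\bibitem{Ha} G. R. Hall, \emph{Bifurcation of an attracting invariant circle: a Denjoy attractor}, Ergodic Theory Dynam. Systems 3 (1983), 87--118.

\bibitem{He} M. Herman, \emph{Conjugaison quasi sym\'etrique des hom\'eomorphismes analytiques du cercle \`a des rotations}, manuscript, 1987.

\bibitem{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{HLW} Y. Huang, J. Li and L. Wang, \emph{On the sharpness of the $C^1$-norm threshold for perturbations in the normally hyperbolic invariant manifold theorem---a toy model perspective}, arXiv:2608.04862.

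\bibitem{KMW} D. Kong, J. E. Massetti and L. Wang, \emph{Quantitative persistence and regularity of invariant graphs for dissipative twist maps}, arXiv:2610.35068.

\bibitem{LC} P. Le Calvez, \emph{Propri\'et\'es des attracteurs de Birkhoff}, Ergodic Theory Dynam. Systems 8 (1988), 241--310.

\bibitem{ORSS} S. \"Ostlund, D. Rand, J. Sethna and E. Siggia, \emph{Universal properties of the transition from quasi-periodicity to chaos in dissipative systems}, Phys. D 8 (1983), 303--342.

\bibitem{Ra} D. Rand, \emph{Existence, non-existence and universal breakdown of dissipative golden invariant tori. I}, Nonlinearity 5 (1992), 639--662.

\bibitem{SW} A. Sorrentino and L. Wang, \emph{On the destruction of invariant Lagrangian graphs for conformal symplectic twist maps}, preprint.

\bibitem{Sw1} G. \'Swi\k atek, \emph{Rational rotation numbers for maps of the circle}, Comm. Math. Phys. 119 (1988), 109--128.

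\bibitem{Sw2} G. \'Swi\k atek, \emph{On critical circle homeomorphisms}, Bol. Soc. Brasil. Mat. 29 (1998), 329--351.

\bibitem{Yo} J.-C. Yoccoz, \emph{Il n'y a pas de contre-exemple de Denjoy analytique}, C. R. Acad. Sci. Paris S\'er. I 298 (1984), 141--144.

\bibitem{ZZ} J. Zhang and R. Zhou, \emph{The breakdown of invariant graphs for dissipative standard maps}, arXiv:2611.40312.

\end{thebibliography}

\end{document}
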